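\documentclass[reqno]{amsart}
\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\data}{\mathrm{data}}

\title[The lower spectrum of quasiperiodic operators]{Absolute continuity and asymptotic expansion of the lower spectrum for quasiperiodic elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

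\begin{document}

\begin{abstract}
We show that a divergence-form elliptic operator on $\R^d$ with Gevrey quasiperiodic coefficients has purely absolutely continuous spectrum near zero. This holds in every dimension, at any contrast, for every phase and for almost every matrix of frequencies. The lower spectrum is generated by exact Bloch waves. For most small wave vectors we expand them to all orders in terms of correctors, and we deduce that homogenization of the wave equation holds uniformly in time. The proof also gives purely absolutely continuous spectrum, at bounded energies, for Schr\"odinger operators on $\R^d$ with small quasiperiodic potentials and most frequencies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and overview of the results}
This paper concerns the spectrum in $L^2(\R^d)$ of
\begin{equation}\label{e.L}
\cL_\e:=-\nabla\cdot\ba\bigl(\tfrac\cdot\e\bigr)\nabla,\qquad \ba(x)=A(\theta+\omega^tx).
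\end{equation}
Here $A$ is a smooth, uniformly elliptic field of symmetric matrices on a torus $\T^M$, $\omega$ is a $d\times M$ matrix of frequencies, and $\theta\in\T^M$ is a phase. If $M>d$, then $\ba$ is in general not periodic. By the work of Kozlov~\cite{Koz}, $\cL_\e$ homogenizes to an operator $-\nabla\cdot\overline\ba\nabla$, and the corrector equations have smooth solutions when $\omega$ is Diophantine. We would like to know how much of the spectral theory of $\cL_\e$ these objects describe.

A two-scale expansion produces approximate eigenfunctions, and something more is needed to pass to true ones. In a bounded domain, or in a confining potential $W$, this is a spectral gap. Our starting point is the work of Armstrong and Venkatraman~\cite{AV}, who expand the eigenvalues and eigenfunctions of $\cL_\e+W$ to high order for periodic $\ba$. Their errors are powers of $\e\lambda^{3/2}/\gamma(\lambda)$, where $\gamma(\lambda)$ is the gap at the homogenized eigenvalue $\lambda$. Such bounds degenerate as one moves up the spectrum or weakens the confinement. When $W=0$ and $\ba$ is periodic, Floquet theory takes the place of the gap. The spectrum below $c\e^{-2}$ is then absolutely continuous and consists of Bloch waves, whose Taylor coefficients are the correctors; see also~\cite{AKS}.

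With neither gaps nor periodicity, approximate eigenfunctions may resonate with one another on all scales. Corrector expansions are known to describe waves in quasiperiodic media over long but finite times~\cite{BeG,DGS,DGR}. From this, Duerinckx and Gloria~\cite{DG} proved that an eigenfunction of $\cL_1$ with a small eigenvalue $\lambda$, if there is one, must spread over a distance of at least $\exp(\lambda^{-c})$. They expect that no such eigenfunction exists, and they record the continuity of the lower spectrum as an open problem.

More is known for Schr\"odinger operators with quasiperiodic potentials. In one dimension, small analytic potentials with Diophantine frequencies give purely absolutely continuous spectrum; see Eliasson~\cite{El} and, on the lattice, Bourgain and Jitomirskaya~\cite{BJ}. In higher dimensions, Karpeshina, Parnovski and Shterenberg~\cite{KPS}, following~\cite{KS}, showed for generic frequencies that the absolutely continuous spectrum contains a half-line. This does not exclude singular spectrum. Shi~\cite{Shi} excluded eigenvalues at low energies for a class of small analytic potentials. To our knowledge, singular continuous spectrum had not been excluded in dimension $d\ge2$, for either type of operator, apart from periodic cases and those that reduce to one dimension.

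We prove that, for almost every $\omega$, there is $\lambda_*>0$ such that
\[
\text{the spectrum of $\cL_\e$ in $[0,\lambda_*\e^{-2})$ is purely absolutely continuous for every $\theta$.}
\]
No smallness of the contrast is assumed. This settles the problem of~\cite{DG} for almost every frequency matrix. We also construct exact Bloch waves whose asymptotic expansion is the formal corrector series. They yield a two-scale expansion of $\varphi(\cL_\e)$, to any order, with an error that depends on the function $\varphi$ only through $\sup|\varphi|$. Thus no spectral gap appears, and there is no restriction on the time scale.

The proof studies the lattice operators $H(\xi)$ obtained by restricting $\cL_1$ to the plane waves with wave vectors $\xi+\omega n$, $n\in\Z^M$. This is Aubry duality, as used in~\cite{GJLS,BJ,Shi}. Ellipticity makes $H(\xi)$ coercive away from the sites where $\xi+\omega n$ is small. Low energy therefore plays the role that large coupling has in the theory of localization, and we can run the multiscale scheme of Bourgain~\cite{B07}, which builds on~\cite{BoG,BGS}; see also~\cite{B05,JLS,KPS}. The plan of Section~\ref{s.est} comes from these works: semialgebraic removal of frequencies, annuli without resonances, Cartan's estimate, and removal of double resonances. We give complete proofs, since our matrices are unbounded and their off-diagonal entries are as large as the diagonal ones. We define resonances by an a priori inequality, which spares us boundary conditions and decay rates.

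Two further steps lead to absolute continuity. The first, which is the main new idea, concerns the density of states. At resolution $s$, it is computed by a matrix of size $|\log s|^C$ that depends polynomially on $\xi$. It therefore consists of only $|\log s|^C$ monotone pieces, and for such a measure a very weak modulus of continuity implies continuity of translations in total variation. (On the one-dimensional lattice, absolute continuity of the density of states was obtained from a Sard-type argument and separation of eigenvalues by Goldstein and Schlag~\cite{GS}.) The second step expands the spectral measures of $\cL_1$ in a Fourier series in $\theta$. Localization for $H(\xi)$ makes this series converge in total variation, which gives the result for every phase.

\subsection{Statements of the main results}
We fix $d,M\ge1$, $\alpha\in(0,1]$ and $\Lambda\ge1$, and write
\[
\data:=(d,M,\alpha,\Lambda),\qquad \Omega:=[-\Lambda,\Lambda]^{d\times M}.
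\]
The torus $\T^M=\R^M/2\pi\Z^M$ carries its normalized measure, and $|n|$ is the maximum norm on $\Z^M$. We assume that $A$ takes values in the real symmetric $d\times d$ matrices and that
\begin{equation}\label{e.hyp}
A\ge \mathrm{Id},\qquad |\widehat A(n)|\le\Lambda e^{-|n|^\alpha}\quad\forall n\in\Z^M .
\end{equation}
Every elliptic field of Gevrey class satisfies~\eqref{e.hyp}, for some $\alpha$ and $\Lambda$, after multiplication by a constant.

\begin{theorem}\label{t.ac}
For every $\delta>0$ there are $\lambda_*(\data,\delta)>0$ and a set $\cE\subseteq\Omega$, depending on $A$, with $|\cE|\le\delta$, such that the following holds. For all $\omega\in\Omega\setminus\cE$, $\theta\in\T^M$ and $\e>0$, the spectrum of $\cL_\e$ in $[0,\lambda_*\e^{-2})$ is purely absolutely continuous.
\end{theorem}

Letting $\delta\to0$ and $\Lambda\to\infty$, we see that almost every $\omega\in\R^{d\times M}$ admits such a $\lambda_*>0$. The spectral subspace in question is nontrivial, because the bottom of the spectrum is zero.

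We next describe the generalized eigenfunctions. Set $\nabla_\omega:=\omega\nabla$ on $\T^M$, and
\[
H(\xi):=-(\nabla_\omega+i\xi)\cdot A(\nabla_\omega+i\xi),\qquad \xi\in\R^d .
\]
If $H(\xi)\Phi=\lambda\Phi$, then the Bloch wave $u(x)=e^{i\xi\cdot x}\Phi(\theta+\omega^tx)$ solves $\cL_1u=\lambda u$. The correctors $\chi_p(\cdot\,;\xi)\in C^\infty(\T^M)$ and the homogenized symbols $\lambda_p(\xi)$ are homogeneous polynomials of degree $p$ in $\xi$. They are defined in Section~\ref{ss.corr}, and satisfy $\chi_0=1$, $\lambda_0=\lambda_1=0$ and $\lambda_2(\xi)=\xi\cdot\overline\ba\xi$.

\begin{theorem}\label{t.bloch}
The set $\cE$ in Theorem~\ref{t.ac} can be chosen so that the following hold for each $\omega\in\Omega\setminus\cE$.
\begin{enumerate}
\item[(i)] For almost every $\xi\in\R^d$, the spectral subspace of $H(\xi)$ for $[0,\lambda_*)$ has an orthonormal basis of eigenfunctions of Gevrey class.
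\item[(ii)] There are a measurable subset $\cG$ of the unit ball and a measurable family of solutions of $H(\xi)\Phi_\xi=\lambda(\xi)\Phi_\xi$, $\xi\in\cG$, with the following property. For all $P,k\in\N_0$ there is $C=C(A,\omega,P,k)$ such that
\begin{equation}\label{e.G}
\bigl|\{|\xi|\le\e\}\setminus\cG\bigr|\le C\e^P\qquad\forall\e\in(0,1]
\end{equation}
and, for every $\xi\in\cG$,
\begin{equation}\label{e.expansion}
\Bigl|\lambda(\xi)-\sum_{p=0}^P\lambda_p(\xi)\Bigr|+\Bigl\|\Phi_\xi-\sum_{p=0}^P\chi_p(\cdot\,;\xi)\Bigr\|_{C^k(\T^M)}\le C|\xi|^{P+1}.
\end{equation}
\end{enumerate}
\end{theorem}

Extend $\lambda$ to $\R^d\setminus\cG$ by $\lambda_2$. With $D=-i\nabla$, define the effective operator and the two-scale expansion of order $P$ by
\[
\overline\cL_\e:=\e^{-2}\lambda(\e D),\qquad
\mathcal S_{\e,P}f(x):=\sum_{p=0}^P\e^p\chi_p\Bigl(\theta+\frac{\omega^tx}\e\,;D\Bigr)f(x),
\]
where the derivatives act only on $f$.

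\begin{theorem}\label{t.global}
Let $\omega$ be as in Theorem~\ref{t.bloch} and let $P\in\N_0$. There is $C=C(A,\omega,P)$ such that
\[
\bigl\|\varphi(\cL_\e)\mathcal S_{\e,P}f-\mathcal S_{\e,P}\,\varphi(\overline\cL_\e)f\bigr\|_{L^2(\R^d)}
\le C\e^{P+1}\sup|\varphi|\;\|\widehat f\|_{L^\infty}
\]
for all $\theta\in\T^M$, all $\e\in(0,1]$, all bounded Borel functions $\varphi$, and all $f$ whose Fourier transform is bounded and supported in the unit ball.
\end{theorem}

For instance, the choice $P=0$ and $\varphi(s)=\cos(t\sqrt{|s|})$ homogenizes the wave equation with an error $O(\e)$, uniformly in $t\in\R$.

Our last result is a multidimensional counterpart of Eliasson's theorem, at bounded energies.

\begin{theorem}\label{t.schr}
For every $\delta>0$ there is $\upsilon(\data,\delta)>0$ with the following property. If $V:\T^M\to\R$ satisfies $|\widehat V(n)|\le\upsilon e^{-|n|^\alpha}$ for all $n$, then there is $\cE\subseteq\Omega$ with $|\cE|\le\delta$ such that, for all $\omega\in\Omega\setminus\cE$ and $\theta\in\T^M$, the spectrum of $-\Delta+V(\theta+\omega^tx)$ in $(-\infty,\Lambda)$ is purely absolutely continuous.
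\end{theorem}

Two questions remain open. As in~\cite{B07}, the set $\cE$ depends on the coefficients and is not given by an arithmetic condition, so we do not reach every Diophantine frequency matrix. We also do not decide whether the lower spectrum has gaps when $d\ge2$.

\section{Preliminaries}

By scaling, it suffices to prove Theorem~\ref{t.ac} for $\e=1$. We prove it together with Theorem~\ref{t.schr} by considering
\[
\cL^\theta:=-\nabla\cdot A(\theta+\omega^tx)\nabla+V(\theta+\omega^tx)
\]
in the following two cases. The number $\upsilon\in(0,1]$ will be chosen in Section~\ref{ss.ind}.
\begin{enumerate}
\item[(a)] $V=0$ and $\lambda_*=\upsilon$.
\item[(b)] $A=\mathrm{Id}$, $|\widehat V(n)|\le\upsilon e^{-|n|^\alpha}$ and $\lambda_*=\Lambda$.
\end{enumerate}
We set
\[
I_0:=(-\lambda_*,\lambda_*),\qquad I:=[-2\lambda_*,2\lambda_*],\qquad\beta:=\alpha/3,\qquad\sigma:=(M+5)/\beta .
\]
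Unless we say otherwise, the constants $C$ and $c$ depend only on $\data$, and so does the meaning of ``large''. We write $Q_N:=\{n\in\Z^M:|n|\le N\}$. The $\ell^2$ norm is $\|\cdot\|$, inner products are antilinear in the first entry, and $T_U$ is the restriction of a matrix $T$ to $U\times U$.

\subsection{The Fibered Operators}
We identify $L^2(\T^M)$ with $\ell^2(\Z^M)$ by Fourier series, and write $\xi_n:=\xi+\omega n$. Let $H(\xi)$ be the self-adjoint operator associated with the closed form
\[
\int_{\T^M}\overline{(\nabla_\omega+i\xi)u}\cdot A(\nabla_\omega+i\xi)u+V|u|^2,
\qquad \sum_n(1+|\omega n|^2)|u(n)|^2<\infty .
\]
Its domain contains the rapidly decreasing sequences, and it acts by the matrix
\[
H(\xi)_{mn}=\xi_m\cdot\widehat A(m-n)\,\xi_n+\widehat V(m-n).
\]
The entries are polynomials of degree at most two in $(\omega,\xi)$, and
\begin{equation}\label{e.cov}
H(\xi+\omega k)_{mn}=H(\xi)_{m+k,n+k}.
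\end{equation}
For $\xi\in\C^d$ and $|z|\le3\Lambda$, the matrix $T=H(\xi)-z$ satisfies
\begin{equation}\label{e.entries}
|T_{mn}|+|\nabla_{\xi,z}T_{mn}|\le C\bigl(1+|\xi|+\min\{|m|,|n|\}\bigr)^2e^{-|m-n|^\alpha/2}.
\end{equation}
In particular, it acts on sequences of polynomial growth. We introduce the spectral measures
\[
\mu^\xi_n(Z):=\langle\delta_n,\one_Z(H(\xi))\delta_0\rangle,\qquad\mu^\xi:=\mu_0^\xi .
\]
They depend continuously on $\xi$ in the vague topology, and $|\mu_n^\xi(Z)|\le\mu^\xi(Z)^{1/2}$.

\begin{lemma}\label{l.dual}
Let $f\in L^2(\R^d)$ and $\varphi\in C_c(\R)$. The function $\theta\mapsto\langle f,\varphi(\cL^\theta)f\rangle$ is continuous, and its $n$th Fourier coefficient is
\[
\int_{\R^d}\overline{\widehat f(\xi+\omega n)}\,\widehat f(\xi)\Bigl(\int\varphi\,d\mu_n^\xi\Bigr)d\xi .
\]
\end{lemma}

\begin{proof}
The coefficients of $\cL^\theta$ are continuous in $\theta$ in the uniform norm. Hence the resolvent, and with it $\varphi(\cL^\theta)$, is norm continuous. Define a unitary map $\mathsf U:L^2(\R^d\times\T^M)\to L^2(\R^d;\ell^2(\Z^M))$ by passing from $F(x,\theta)$ to $F(x,\theta-\omega^tx)$ and then taking the unitary Fourier transform in both variables. It turns translation in $x$ by $y$ into multiplication by $e^{iy\cdot\xi_n}$, and therefore $\nabla_x$ into $i\xi_n$. It turns multiplication by $A(\theta+\omega^tx)$ into convolution with $\widehat A$, and likewise for $V$. Comparing closed forms, we find that $\mathsf U$ conjugates $\int^\oplus\cL^\theta\,d\theta$ to $\int^\oplus H(\xi)\,d\xi$. Finally, $\mathsf U$ maps $f(x)e^{in\cdot\theta}$ to $\widehat f(\xi+\omega n)\delta_n$, which gives the formula.
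\end{proof}

We will also use the Combes--Thomas estimate in the following form.

\begin{lemma}\label{l.CT}
Let $U\subseteq\Z^M$, and let $S$ be a bounded operator on $\ell^2(U)$ with $\|S^{-1}\|\le2$ and $|S_{mn}|\le\Lambda e^{-|m-n|^\alpha}$ for $m\ne n$. Then $|(S^{-1})_{mn}|\le4e^{-c|m-n|^\alpha}$.
\end{lemma}

\begin{proof}
Fix $m,n$ and let $h(k):=\exp(c\min\{|k-n|,|m-n|\}^\alpha)$. Then $|h(k)/h(l)-1|\le e^{c|k-l|^\alpha}-1$. For small $c$, Schur's test gives $\|hSh^{-1}-S\|\le\frac14$. Hence $\|hS^{-1}h^{-1}\|\le4$, and we take the $(m,n)$ entry.
\end{proof}

\subsection{The Correctors and the Homogenized Symbols}\label{ss.corr}
Here $V=0$. By the Borel--Cantelli lemma, almost every $\omega$ satisfies
\begin{equation}\label{e.dioph}
|\omega n|\ge c_\omega|n|^{-M-1}\qquad\forall n\ne0
\end{equation}
for some $c_\omega>0$. For such $\omega$, the equation $H(0)\chi=g$ has a unique smooth solution of mean zero whenever $g$ is smooth and of mean zero. Indeed, the row and the column of $H(0)$ with index $0$ vanish, and the matrix $(|\omega m|^{-1}H(0)_{mn}|\omega n|^{-1})_{m,n\ne0}$ is bounded below by the identity. By Lemma~\ref{l.CT}, its inverse preserves rapid decay.

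Write $H(\xi)=H(0)+H^{(1)}+H^{(2)}$, with $H^{(k)}$ homogeneous of degree $k$ in $\xi$. Starting from $\chi_{-1}=0$, $\chi_0=1$ and $\lambda_0=0$, define recursively
\[
\lambda_p:=\int_{\T^M}\bigl(H^{(1)}\chi_{p-1}+H^{(2)}\chi_{p-2}\bigr),\qquad
H(0)\chi_p=-H^{(1)}\chi_{p-1}-H^{(2)}\chi_{p-2}+\sum_{k=1}^p\lambda_k\chi_{p-k},
\]
with $\chi_p$ of mean zero for $p\ge1$. Then $\lambda_1=0$, the function $-i\chi_1$ is the usual corrector in the direction $\xi$, and $\lambda_2=\xi\cdot\overline\ba\xi$. By construction, the partial sums $\chi_{\le P}$ and $\lambda_{\le P}$ satisfy
\begin{equation}\label{e.quasi}
\bigl\|(H(\xi)-\lambda_{\le P})\chi_{\le P}\bigr\|=O(|\xi|^{P+1})\qquad\text{as }\xi\to0 .
\end{equation}

\subsection{Semialgebraic Sets and Cartan's Estimate}
A subset of $\R^k$ has \emph{complexity at most} $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. We use the following standard facts, in which $C$ depends only on the number of variables; see~\cite{BPR} and~\cite[Chapter 9]{B05}.
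\begin{enumerate}
\item[(S1)] A coordinate projection of a set of complexity at most $B$ has complexity at most $B^C$. Consequently, a fixed first-order formula, applied to sets of complexity at most $B$, defines a set whose complexity is at most a fixed power of $B$.
\item[(S2)] A family of $m$ polynomials on $\R^k$ of degree at most $B$ realizes at most $(CBm)^k$ patterns of signs.
\item[(S3)] A semialgebraic map is $C^1$ on an open set which has full measure in its domain.
\end{enumerate}
Note also that a subset of $\R$ of complexity at most $B$ has at most $B^C$ connected components.

\begin{lemma}\label{l.select}
Let $Z\subseteq\Omega\times[-R,R]^d$ have complexity at most $B$, and let $X$ be its projection to $\Omega$. There is a semialgebraic map $y:X\to\R^d$, with graph contained in $Z$, such that
\[
\int_X|\nabla y(\omega)|\,d\omega\le B^CR .
\]
\end{lemma}

\begin{proof}
Choose the coordinates of $y(\omega)$ one after another, each time taking the midpoint of the leftmost component of the set of admissible values. By (S1), the graph of $y$ has complexity at most $B^C$. Restrict a coordinate $y_i$ to a line parallel to an axis. Each level set has at most $B^C$ components, so it contains at most $B^C$ points at which the derivative along the line exists and is nonzero. By (S3) and the one-dimensional area formula, the integral of the absolute value of this derivative is at most $2RB^C$ on almost every line. Now apply Fubini's theorem.
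\end{proof}

Finally, we recall Cartan's estimate~\cite[Lecture 11]{Lev}. Let $F$ be holomorphic, with $|F|\le1$, in the disc $\{|t|<r\}$. Suppose that $|F(t_*)|\ge e^{-Y}$ for some $|t_*|\le r/20$. Then, for every $h\ge1$ and with an absolute constant $C$,
\begin{equation}\label{e.cartan}
\bigl|\{t\in[-r/20,r/20]:|F(t)|<e^{-ChY}\}\bigr|\le re^{-h}.
\end{equation}

\section{Estimates for the Fibered Operators}\label{s.est}

\subsection{Local Estimates}
Let $w(n):=c_0(1+|n|)^{-2M}$, with $c_0$ chosen so that $\sum w(n)=\frac1{16}$, and put $\|u\|_*^2:=\sum w(n)|u(n)|^2$. Then
\begin{equation}\label{e.star}
\|u\|_*\le\tfrac14\|u\|_\infty,\qquad|u(n)|\le C(1+|n|)^M\|u\|_*,\qquad\|u(\cdot+n)\|_*\le(1+|n|)^M\|u\|_* .
\end{equation}
We call $(\xi,E)\in\R^d\times\R$ \emph{$N$-good} if
\begin{equation}\label{e.good}
|u(0)|^2\le e^{2N}\|\one_{Q_N}(H(\xi)-E)u\|^2+\|u\|_*^2\qquad\text{whenever }\|u\|_*<\infty .
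\end{equation}
Let $\cB_N(\omega,E)$ be the set of $\xi$ for which this fails. It decreases as $N$ increases. We say that the \emph{site} $m$ is $N$-good for $(\xi,E)$ if $(\xi_m,E)$ is $N$-good. In that case~\eqref{e.cov} gives, for all bounded $v$,
\begin{equation}\label{e.site}
|v(m)|\le e^N\|\one_{m+Q_N}(H(\xi)-E)v\|+\tfrac14\|v\|_\infty .
\end{equation}

\begin{lemma}\label{l.poly}
There is a real polynomial $\Pi_N$, of degree at most $CN^M$, such that $\xi\in\cB_N(\omega,E)$ if and only if $\Pi_N(\omega,\xi,E)>0$.
\end{lemma}

\begin{proof}
Let $T=H(\xi)-E$. By the Riesz representation theorem, \eqref{e.good} holds if and only if
\[
u(0)=\langle g_1,e^N\one_{Q_N}Tu\rangle+\langle g_2,w^{1/2}u\rangle\qquad\forall u
\]
for some $(g_1,g_2)\in\ell^2(Q_N)\oplus\ell^2(\Z^M)$ of norm at most one. Writing $g=e^Ng_1$, this means that
\[
J:=\min_{g\in\ell^2(Q_N)}\Bigl\{e^{-2N}\|g\|^2+\|w^{-1/2}(\delta_0-Tg)\|^2\Bigr\}\le1 .
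\]
We have $J=w(0)^{-1}-\langle b,G^{-1}b\rangle$, where $b=w(0)^{-1}\one_{Q_N}T\delta_0$ and $G=e^{-2N}+(Tw^{-1}T)_{Q_N}$ is positive definite. The entries of $b$ and $G$ are polynomials of degree at most four in $(\omega,\xi,E)$, since the series defining them converge coefficientwise. We take $\Pi_N:=(J-1)\det G$.
\end{proof}

The next lemma is the only one in this section that uses the smallness of $\upsilon$.

\begin{lemma}\label{l.init}
Let $N$ be large, let $s:=\exp(-N^\beta)$, and suppose that $\upsilon\le s^3$. For all $\omega\in\Omega$ and $E\in I$, the set $\cB_N(\omega,E)$ is contained in $\{|\xi|\le CN\}$ and meets every line in a set of length at most $CN^Ms$.
\end{lemma}

\begin{proof}
It suffices to show that $(\xi,E)$ is $N$-good if, for all $n\in Q:=Q_N$,
\[
|\xi_n|\ge s\quad\text{in case (a)},\qquad\bigl||\xi_n|^2-E\bigr|\ge s^2\quad\text{in case (b)} .
\]
Put $\varpi(n):=\max\{|\xi_n|,s\}$ in case (a) and $\varpi(n):=s$ in case (b). Let $T=H(\xi)-E$ and $S:=\varpi^{-1}T\varpi^{-1}$. In both cases $|S_{mn}|\le\Lambda e^{-|m-n|^\alpha}$ for $m\neq n$.

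In case (a), ellipticity gives $\langle v,H(\xi)v\rangle\ge\sum|\xi_n|^2|v(n)|^2$. As $|E|\le s^2/2$, we get $S_Q\ge\frac12$. In case (b), $S_Q$ is the sum of a diagonal matrix with entries of modulus at least one and a matrix of norm at most $Cs$. Thus Lemma~\ref{l.CT} applies to $S_Q$ in both cases. From
\[
S_Q(\one_Q\varpi u)=\one_Q\varpi^{-1}Tu-\one_QS\one_{Q^c}\varpi u
\]
we obtain
\[
\varpi(0)|u(0)|\le2s^{-1}\|\one_QTu\|+CN^M\sum_{|n|>N}e^{-c|n|^\alpha}\varpi(n)|u(n)| .
\]
We have $\varpi(0)\ge s$ and $\varpi(n)/\varpi(0)\le1+C|n|/s$. Since $\beta<\alpha\le 1$, it follows for large $N$ that $|u(0)|\le\frac12e^N\|\one_QTu\|+\frac12\|u\|_*$. This implies~\eqref{e.good}.
\end{proof}

Solutions decay across a region of good sites, even after a small perturbation of the parameters.

\begin{lemma}\label{l.decay}
Let $N$ be large, $L\ge N^{1/\beta}$, $\xi\in\R^d$ and $E\in I$. Let $T':=H(\xi')-z$, where $\xi'\in\R^d$, $z\in\C$ and $|\xi'-\xi|+|z-E|\le e^{-2N}$. Let $\|u\|_*<\infty$.
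\begin{enumerate}
\item[(i)] If $|\xi|+L\le e^{N/8}$ and all sites of $Q_L$ are $N$-good for $(\xi,E)$, then
\[
|u(0)|\le2e^N\|\one_{Q_{2L}}T'u\|+e^{-L^\beta}\|u\|_* .
\]
\item[(ii)] If $|\xi|+L\le e^{\sqrt N}$ and all sites of $U:=\{L\le|n|\le7L\}$ are $N$-good for $(\xi,E)$, then
\[
\|T'\one_{Q_{4L}}u-\one_{Q_{4L}}T'u\|\le e^{2N}\bigl(\|\one_UT'u\|+e^{-L^\beta}\|u\|_*\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\ell:=\lfloor\sqrt L\rfloor\ge2N$. For $m\in Q_L$, apply~\eqref{e.site} to $v=\one_{m+Q_\ell}u$. By~\eqref{e.entries}, replacing $H(\xi)-E$ by $T'$ on the right side costs at most
\[
CN^{M/2}e^Ne^{-2N}e^{N/4}\|v\|_\infty\le\tfrac14\|v\|_\infty .
\]
Replacing $T'v$ by $T'u$ involves only entries $T'_{kn}$ with $|k|\le2L$ and $|k-n|\ge\ell/2$. By~\eqref{e.entries}, \eqref{e.star} and the inequality $N\le L^{\alpha/3}$, this costs at most $\exp(-cL^{\alpha/2})\|u\|_*$. Hence the numbers $\Theta_i:=\max_{Q_{i\ell}}|u|$ satisfy
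\[
\Theta_i\le e^N\|\one_{Q_{2L}}T'u\|+\exp(-cL^{\alpha/2})\|u\|_*+\tfrac12\Theta_{i+1},\qquad0\le i<\ell .
\]
We iterate this and use $2^{-\ell}\Theta_\ell\le C2^{-\ell}L^M\|u\|_*$.

(ii) If $3L\le|n|\le5L$, then (i), applied at $\xi_n$ to $u(\cdot+n)$, gives
\[
|u(n)|\le2e^N\|\one_UT'u\|+CL^Me^{-L^\beta}\|u\|_* .
\]
The $(m,n)$ entry of the commutator $[T',\one_{Q_{4L}}]$ vanishes unless exactly one of $m,n$ belongs to $Q_{4L}$. It is then bounded by $Ce^{2\sqrt N}e^{-|m-n|^\alpha/2}$. For the $CL^M$ columns with $3L\le|n|\le5L$ we use the last display. In the other columns the nonzero entries have $|m-n|\ge L$, and together they contribute at most $e^{-cL^\alpha}\|u\|_*$. The claim follows, since $e^{C\sqrt N}\le e^{N/2}$.
\end{proof}

\subsection{Removal of Resonant Frequencies}
The following lemma says that $\omega n$ behaves like a variable independent of $\omega$, once $|n|$ exceeds a power of the complexity. It is a version of the transversality lemma in~\cite[Chapter 9]{B05}. Sections of sets are denoted by subscripts.

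\begin{lemma}\label{l.subst}
Let $0\le k\le d(d+2)$, $1\le K\le K'$ and $0<\rho\le(K')^{-M}$. Let
\[
S\subseteq\Omega\times[-B,B]^d\times[-B,B]^k
\]
have complexity at most $B$. There are $C_1(\data)\ge1$ and a set $\cE\subseteq\Omega$, with $|\cE|\le B^{C_1}/K$, such that the following holds. If $\omega\in\Omega\setminus\cE$, $|S_\omega|<\rho^{d+k}$ and $K\le|n|\le K'$, then
\[
\omega n\notin S_\omega\quad\text{if }k=0,\qquad\qquad|S_{\omega,\omega n}|\le B^{C_1}\rho\quad\text{if }k\ge1 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $k=0$, and let $\Pi(\omega,y)$ be the product of the nonzero polynomials that describe $S$. We put in $\cE$ the null set of $\omega$ for which $\Pi(\omega,\cdot)\equiv0$.

For any other $\omega$, suppose that $|S_\omega|<\rho^d$ and $\omega n\in S_\omega$. The cube $\omega n+[-\rho,\rho]^d$ is not contained in $S_\omega$, so it contains a zero $y$ of $\Pi(\omega,\cdot)$. Some derivative of $\Pi(\omega,\cdot)$ is nonzero at $y$. Hence one of the at most $B^C$ polynomials $F=\partial_y^\gamma\Pi$ is such that $(\omega,y)$ belongs to
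\[
Z:=\{(\omega,y)\in\Omega\times[-2B,2B]^d:\ F=0,\ \nabla_yF\ne0\}.
\]
It follows that $(\omega,y)$ lies in one of the two sets
\[
Z_0:=Z\cap\{|\nabla_\omega F|\ge\tfrac K2|\nabla_yF|\},\qquad
Z_n:=(Z\setminus Z_0)\cap\{y-\omega n\in[-\rho,\rho]^d\}.
\]
In this proof $\nabla_\omega$ is the gradient in the variable $\omega$, and gradients are measured in Euclidean norms. Let $X_0$ and $X_n$ be the projections of $Z_0$ and $Z_n$ to $\Omega$.

Apply Lemma~\ref{l.select} to $Z_0$. Differentiating $F(\omega,y(\omega))=0$ gives $|\nabla_\omega F|\le|\nabla_yF||\nabla y|$ almost everywhere on $X_0$. Thus $|\nabla y|\ge K/2$ there, and $|X_0|\le B^C/K$.

Next apply Lemma~\ref{l.select}, with $R=\rho$, to $\{(\omega,y-\omega n):(\omega,y)\in Z_n\}$, and call the resulting map $f$. Differentiating $F(\omega,\omega n+f(\omega))=0$ gives
\[
\nabla_\omega F+\nabla_yF\otimes n+\sum_{i=1}^d\partial_{y_i}F\,\nabla f_i=0
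\]
almost everywhere on $X_n$. The second term has norm at least $K|\nabla_yF|$, and the first has norm less than $\frac K2|\nabla_yF|$. Thus $|\nabla f|\ge K/2$, and $|X_n|\le B^C\rho/K$.

There are at most $C/\rho$ values of $n$. We add all the sets $X_0$ and $X_n$, for all $F$, to $\cE$.

\smallskip
\emph{Step 2.} Let $k\ge1$. Call a subset of $\R^0$ \emph{thick} if it is nonempty. Recursively, call $Y\subseteq\R^k$ thick if the set of $t$ for which $Y_t\subseteq\R^{k-1}$ is thick contains an interval of length $\rho$. A thick semialgebraic set has measure at least $\rho^k$.

Conversely, let $Y\subseteq[-B,B]^k$ have complexity at most $B$, and suppose that it is not thick. By (S1), the set of $t$ with $Y_t$ thick has at most $B^C$ components, each of length at most $\rho$. Induction on $k$ therefore gives $|Y|\le B^C\rho$.

By (S1), the set $S':=\{(\omega,y):S_{\omega,y}\text{ is thick}\}$ has complexity at most $B^C$. Moreover $|S'_\omega|\le\rho^{-k}|S_\omega|$. We conclude by applying Step 1 to $S'$.
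\end{proof}

Let $\kappa\ge10/\beta$ be a large exponent, which the next two proofs fix in terms of $\data$. In these proofs $C$ does not depend on $\kappa$, while $N$ is large depending also on $\kappa$. Consider the following property of $\omega$:
\begin{equation}\tag{$\mathrm{LD}_N$}
\begin{minipage}{0.8\textwidth}
For every $E\in I$, the set $\cB_N(\omega,E)$ lies in $\{|\xi|\le N\}$ and meets every line parallel to $e_1$ in a set of length at most $\exp(-N^{2/\kappa})$.
\end{minipage}
\end{equation}

\begin{lemma}\label{l.annulus}
For large $N$ there is $\cE_N\subseteq\Omega$, with $|\cE_N|\le1/N$, such that the following holds. Suppose that $\omega\in\Omega\setminus\cE_N$ satisfies $(\mathrm{LD}_N)$. Then, for all $|\xi|\le N$ and $E\in I$, there is $K$ with
\[
N^\kappa\le K\qquad\text{and}\qquad7K^\sigma\le N^{\kappa^2}
\]
such that all sites $n$ with $K\le|n|\le7K^\sigma$ are $N$-good for $(\xi,E)$.
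\end{lemma}

\begin{proof}
Let $r:=d+2$ and $\eta:=\exp(-N^{2/\kappa})$. Let $S^0$ be the set of
\[
(\omega,y_1,\dots,y_r)\in\Omega\times([-2N,2N]^d)^r
\]
for which some $(\xi,E)\in\R^d\times I$ satisfies $\xi+y_i\in\cB_N(\omega,E)$ for all $i$. By Lemma~\ref{l.poly} and (S1), it has complexity at most $B_0:=N^C$.

\smallskip
\emph{Step 1.} We show that $(\mathrm{LD}_N)$ implies $|S^0_\omega|\le N^C\eta$, using the double sampling argument of Vapnik and Chervonenkis~\cite{VC}. Let $m:=\lfloor1/(2\eta)\rfloor$, and let $y_1,\dots,y_m$ be independent and uniform in $[-2N,2N]^d$. Let $\pi_0$ be the probability that $(y_1,\dots,y_r)\in S^0_\omega$. For each subset $J\subseteq\{1,\dots,m\}$ with $r$ elements, consider the event that
\[
\{i:\xi+y_i\in\cB_N(\omega,E)\}=J\qquad\text{for some }(\xi,E)\in\R^d\times I .
\]
Each set $\cB_N(\omega,E)-\xi$ has probability at most $\eta$. Conditioning on $(y_i)_{i\in J}$, we see that the event has probability at least $\pi_0(1-m\eta)\ge\pi_0/2$. By (S2) in the $d+1$ variables $(\xi,E)$, at most $(CN^Mm)^{d+1}$ of these events can occur together. Hence
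\[
\frac{\pi_0}2\binom m{d+2}\le(CN^Mm)^{d+1}.
\]
Thus $\pi_0\le N^C/m$, as required.

\smallskip
\emph{Step 2.} Let $b:=C_1(\sigma M+2)+2$ and $K_i:=N^{\kappa b^{i-1}}$ for $1\le i\le r$. If $\kappa\ge b^r$, then $7K_r^\sigma\le N^{\kappa^2}$. Define $U_i:=\{K_i\le|n|\le7K_i^\sigma\}$ and, for $1\le i<r$,
\[
S^i:=\bigcup_{n\in U_i}\bigl\{(\omega,y_{i+1},\dots,y_r):(\omega,\omega n,y_{i+1},\dots,y_r)\in S^{i-1}\bigr\}.
\]
Take $\kappa$ so large that $B_0^{C_1}\le K_1N^{-2}$. By induction, $S^i$ has complexity at most $|U_i|B_{i-1}\le B_i:=K_i^{\sigma M+2}$, and $B_i^{C_1}\le K_{i+1}N^{-2}$.

For $1\le i\le r$, apply Lemma~\ref{l.subst} to $S^{i-1}$, with
\[
K=K_i,\qquad K'=7K_i^\sigma,\qquad\rho=\rho_i:=\eta^{(2dr)^{-i}} .
\]
Let $\cE_N$ be the union of the $r$ exceptional sets. Its measure is at most $rN^{-2}\le1/N$.

Let $\omega\notin\cE_N$ satisfy $(\mathrm{LD}_N)$. We claim that $|S^{i-1}_\omega|<\rho_i^{dr}$ for $1\le i\le r$. For $i=1$ this follows from Step 1, as $\rho_1^{dr}=\eta^{1/2}$. If it holds for some $i<r$, then Lemma~\ref{l.subst} gives
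\[
|S^i_\omega|\le|U_i|B_{i-1}^{C_1}\rho_i<\rho_i^{1/2}=\rho_{i+1}^{dr}.
\]
The claim follows. A last application of Lemma~\ref{l.subst} shows that $\omega n\notin S^{r-1}_\omega$ for all $n\in U_r$. In other words, $(\omega n_1,\dots,\omega n_r)\notin S^0_\omega$ whenever $n_i\in U_i$ for each $i$.

Now let $|\xi|\le N$ and $E\in I$. If each $U_i$ contained a site $n_i$ that is not $N$-good, then $|\omega n_i|\le2N$ by $(\mathrm{LD}_N)$, and $(\omega n_1,\dots,\omega n_r)$ would belong to $S^0_\omega$. So one of the $U_i$ consists of good sites, and we take $K=K_i$.
\end{proof}

\begin{lemma}\label{l.double}
For large $N$ there is $\cE'_N\subseteq\Omega$, with $|\cE_N'|\le1/N$, such that the following holds. For each $\omega\in\Omega\setminus\cE'_N$ satisfying $(\mathrm{LD}_N)$ there is a set $X_N\subseteq\R^d$, with $|X_N|\le\exp(-N^{1/\kappa})$, which has this property. If $|\xi|\le N$, $\xi\notin X_N$, and $E\in I$ is an eigenvalue of $H(\xi)_Q$, where $Q=Q_{N^{\kappa^2}}$, then all sites with
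\[
N^{\kappa^3}\le|n|\le3N^{\kappa^4}
\]
are $N$-good for $(\xi,E)$.
\end{lemma}

\begin{proof}
Let $S$ be the set of $(\omega,y,\xi)$, with $\omega\in\Omega$, $|y|\le2N$ and $|\xi|\le N$, for which some $E\in I$ satisfies
\[
\det(H(\xi)_Q-E)=0\qquad\text{and}\qquad\Pi_N(\omega,\xi+y,E)>0 .
\]
It has complexity at most $N^{C\kappa^2}$. For each $\xi$ there are at most $|Q|$ choices of $E$, so $(\mathrm{LD}_N)$ gives $|S_\omega|\le N^{C\kappa^2}\exp(-N^{2/\kappa})$. Apply Lemma~\ref{l.subst} with $k=d$, $K=N^{\kappa^3}$, $K'=3N^{\kappa^4}$ and $\rho=\exp(-N^{2/\kappa}/(4d))$. The exceptional set has measure at most $N^{C\kappa^2-\kappa^3}$, which is at most $1/N$ if $\kappa$ is large. We take $X_N:=\bigcup_{K\le|n|\le K'}S_{\omega,\omega n}$. As before, a site that is not good has $|\omega n|\le2N$, and this would force $\xi\in X_N$.
\end{proof}

\subsection{Induction on Scales}\label{ss.ind}
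The exponent $\kappa$ is now fixed. Given $\delta>0$, choose $N_0$ large, depending on $\data$ and $\delta$, and set
\[
N_j:=N_0^{\kappa^j},\qquad\upsilon:=\exp(-3N_2^\beta).
\]
Let $\cE$ be the union of the sets $\cE_{N_j}$ and $\cE'_{N_j}$, $j\ge1$, and of the null set on which~\eqref{e.dioph} fails. Then $|\cE|\le\sum_{j\ge1}2/N_j\le\delta$. \emph{From now on we fix $\omega\in\Omega\setminus\cE$.} The length allowed in $(\mathrm{LD}_{N_j})$ is $\exp(-N_{j-1}^2)$.

\begin{proposition}\label{p.LD}
The property $(\mathrm{LD}_{N_j})$ holds for every $j\ge1$.
\end{proposition}

\begin{proof}
By monotonicity and Lemma~\ref{l.init}, $\cB_{N_j}\subseteq\cB_{N_0}\subseteq\{|\xi|\le N_1\}$. The same lemma gives the bound on lengths for $j=1$ and $j=2$. Let $j\geq 1$ and write
\[
N=N_j,\qquad N'=N_{j+1},\qquad N''=N_{j+2}.
\]
We assume $(\mathrm{LD}_N)$ and $(\mathrm{LD}_{N'})$, and prove $(\mathrm{LD}_{N''})$.

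Fix $E\in I$ and $|\xi|\le N$, and let $r:=e^{-6N}$. It suffices to show that
\begin{equation}\label{e.goal}
\bigl|\{|t|\le r/20:\xi+te_1\in\cB_{N''}(\omega,E)\}\bigr|\le r\exp\bigl(-2(N')^2\bigr),
\end{equation}
since each chord of the ball $\{|\xi|\le N\}$ parallel to $e_1$ is covered by $CN/r$ such segments. Let $K\ge N'$ be given by Lemma~\ref{l.annulus}, and set
\[
L:=K^\sigma,\qquad Q:=Q_{7L},\qquad U:=Q\setminus Q_K,\qquad T(t):=H(\xi+te_1)-E .
\]
Note that $L^\beta=K^{M+5}$ and $7L\le N''$.

\smallskip
\emph{Step 1.} Let $G(t):=(T(t)^2)_Q$. Its entries are polynomials in $t$. By~\eqref{e.entries}, $G(t)$ and $G'(t)$ have norm at most $(N'')^C\le e^N$ for complex $|t|\le1$. For real $t$ and $v$ supported in $Q$, we have $\langle v,G(t)v\rangle=\|T(t)v\|^2$.

Suppose that $t$ is real, $\widetilde N\ge N$, and all sites of a set $\widetilde U\subseteq Q$ are $\widetilde N$-good for $(\xi+te_1,E)$. If $v$ is supported in $\widetilde U$, then~\eqref{e.site} gives $\|v\|_\infty\le\frac43e^{\widetilde N}\|T(t)v\|$. Since $\frac43|Q|^{1/2}\le e^N$, it follows that
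\begin{equation}\label{e.gram}
G(t)_{\widetilde U}\ge e^{-4\widetilde N}.
\end{equation}

\smallskip
\emph{Step 2.} By~\eqref{e.gram}, $G(0)_U\ge e^{-4N}$. Therefore $\|(G(t)_U)^{-1}\|\le2e^{4N}$ for complex $|t|\le r$. On this disc the Schur complement
\[
\Sigma(t):=G_{Q_K}-\one_{Q_K}G\,\one_U(G_U)^{-1}\one_UG\,\one_{Q_K}
\]
is holomorphic, and $\|\Sigma(t)\|\le e^{7N}$.

By $(\mathrm{LD}_{N'})$, all sites of $Q$ are $N'$-good for $(\xi+te_1,E)$, except for real $t$ in a set of length at most $|Q|e^{-N^2}<r/20$. Choose a real $t_*$ outside this set with $|t_*|\le r/20$. Then $G(t_*)\ge e^{-4N'}$ by~\eqref{e.gram}. Since $\Sigma^{-1}$ is a diagonal block of $G^{-1}$, we also have $\Sigma(t_*)\ge e^{-4N'}$. Thus $F(t):=\det(e^{-7N}\Sigma(t))$ satisfies $|F|\le1$ on the disc and $|F(t_*)|\ge\exp(-CK^MN')$.

Apply~\eqref{e.cartan} with $h=2(N')^2$, and recall that $N'\le K$. For all real $|t|\le r/20$ outside a set of the length allowed in~\eqref{e.goal}, we obtain $|F(t)|\ge\exp(-CK^{M+3})$. The smallest singular value of a contraction is at least the modulus of its determinant. The block formula for $G^{-1}$ now gives $\|G(t)^{-1}\|\le\exp(K^{M+4})$. In particular,
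\begin{equation}\label{e.nores}
\|v\|\le\exp(K^{M+4})\|T(t)v\|\qquad\text{for all $v$ supported in $Q$}.
\end{equation}

\smallskip
\emph{Step 3.} Take such a $t$, and let $\|u\|_*<\infty$. Apply~\eqref{e.nores} to $v=\one_{Q_{4L}}u$ and use Lemma~\ref{l.decay}(ii). This gives
\begin{align*}
|u(0)|&\le2\exp(K^{M+4}+2N)\Bigl(\|\one_QT(t)u\|+\exp(-K^{M+5})\|u\|_*\Bigr)\\
&\le\tfrac12e^{N''}\|\one_{Q_{N''}}T(t)u\|+\tfrac12\|u\|_* .
\end{align*}
Hence $(\xi+te_1,E)$ is $N''$-good, and~\eqref{e.goal} is proved.
\end{proof}

We write $H_j(\xi)$ for the restriction of $H(\xi)$ to $Q_{N_{j+2}}$. The following consequence of the proposition will be used twice. Note that it has no exceptional set of wave vectors.

\begin{lemma}\label{l.trunc}
Let $j\ge1$, $|\xi|\le N_j$, $E\in I$ and $|z-E|\le e^{-2N_j}$. Suppose that $\|u\|_*<\infty$ and that $f:=(H(\xi)-z)u$ is a multiple of $\delta_0$. Then there is $v\in\ell^2(Q_{N_{j+2}})$ with $v(0)=u(0)$ and
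\[
\|(H_j(\xi)-z)v-f\|\le\exp(-N_{j+1}^2)\|u\|_* .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{p.LD}, Lemma~\ref{l.annulus} applies with $N=N_j$. Take $L=K^\sigma$ and $v=\one_{Q_{4L}}u$. The claim follows from Lemma~\ref{l.decay}(ii), since $L^\beta\ge N_{j+1}^{M+5}$.
\end{proof}

\section{Absolute Continuity of the Lower Spectrum}

\subsection{The Density of States}
Call a finite nonnegative measure on $\R$ \emph{simple} if it is a point mass, or if it has a density which is monotone on an interval and zero elsewhere. A simple measure $\nu$ satisfies
\begin{equation}\label{e.simple}
\|\nu(\cdot-h)-\nu\|_{\mathrm{TV}}\le2\sup_J\nu(J),
\end{equation}
where $J$ ranges over the closed intervals of length $|h|$. This is clear for a point mass. For a density $g$, the layer cake formula shows that the left side equals $2\int_0^\infty\min\{|h|,|\{g>y\}|\}\,dy$. This is $2\nu(J)$, where $J$ is placed at the end of the interval at which $g$ is largest.

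\begin{lemma}\label{l.tame}
Let $G(t)$ be a Hermitian matrix of size $n$ whose entries are polynomials of degree at most two in $t\in\R$. Let $\mu_t$ be its spectral measure at a fixed unit vector $e$. Then $\int_0^1\mu_t\,dt$ is a sum of at most $Cn^3$ simple measures.
\end{lemma}

\begin{proof}
By Rellich's theorem~\cite[Chapter II, \S6]{Kato}, the eigenvalues and an orthonormal basis of eigenvectors can be chosen real analytic in $t$. Hence $\mu_t=\sum_km_k(t)\delta_{E_k(t)}$ with at most $n$ terms, where the $E_k$ are distinct analytic functions and the $m_k\ge0$ are analytic and not identically zero. Write
\[
\sum_k\frac{m_k(t)}{E_k(t)-x}=\langle e,(G(t)-x)^{-1}e\rangle=\frac{q(t,x)}{p(t,x)}
\]
with coprime real polynomials $p,q$ of degree at most $2n$. They have finitely many common zeros. For $t$ outside a discrete set, each $E_k(t)$ is therefore a simple zero of $p(t,\cdot)$. On the graph of $E_k$, wherever $p_x\ne0$, we obtain
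\[
m_k=-q/p_x,\qquad E_k'=-p_t/p_x .
\]

If $E_k$ is constant, it contributes a point mass. Otherwise $m_k/E_k'=q/p_t$, and the derivative of this function along the graph is $g/(p_xp_t^2)$, where
\[
g:=p_x(q_tp_t-qp_{tt})-p_t(q_xp_t-qp_{tx}).
\]
By analyticity, the graph lies in an irreducible component of $\{p=0\}$. By B\'ezout's theorem, $p_x$ and $p_t$ have at most $Cn^2$ zeros on the graph, and so does $g$ unless it vanishes there identically. These zeros divide $[0,1]$ into at most $Cn^2$ intervals. On each of them $E_k$ is strictly monotone and $m_k/|E_k'|$ is monotone. The image of $m_k(t)\,dt$ on such an interval under $E_k$ is a simple measure.
\end{proof}

\begin{proposition}\label{p.dos}
If $Z\subseteq I_0$ is a Borel set of Lebesgue measure zero, then $\mu^\xi(Z)=0$ for almost every $\xi\in\R^d$.
\end{proposition}

\begin{proof}
Fix $\xi\in\R^d$ and put $\xi(t):=\xi+te_1$. By Fubini's theorem, it suffices to show that $\nu:=\int_0^1\mu^{\xi(t)}\,dt$ is absolutely continuous on $I_0$. Define $\nu_j$ in the same way, with $H_j$ in place of $H$. Let $\mathsf P_s(E):=s/(\pi(E^2+s^2))$ be the Poisson kernel, and let $s_j:=e^{-2N_j}$. We consider only $j\ge3$ so large that $|\xi|+1\le N_{j-1}$ and $\sqrt{s_j}\le\lambda_*$.

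\smallskip
\emph{Step 1.} We claim that
\begin{equation}\label{e.dos1}
|\mathsf P_s*\nu-\mathsf P_s*\nu_j|\le s_j\quad\text{on }I_0,\qquad\text{for }s\in\{s_j,s_{j+1}\}.
\end{equation}
Let $E\in I_0$, $z=E+is$ and $u=(H(\xi(t))-z)^{-1}\delta_0$, so that $\|u\|_*\le1/s$. Let $v$ be given by Lemma~\ref{l.trunc}. Since $\|(H_j-z)^{-1}\|\le1/s$ and $v(0)=u(0)$,
\[
\bigl|u(0)-\langle\delta_0,(H_j(\xi(t))-z)^{-1}\delta_0\rangle\bigr|\le s^{-2}\exp(-N_{j+1}^2)\le s_j .
\]
Taking imaginary parts and integrating in $t$ gives~\eqref{e.dos1}.

\smallskip
\emph{Step 2.} Let $J$ be a closed interval of length at most $\sqrt{s_j}$ that contains a point $E\in I$. We claim that
\begin{equation}\label{e.dos2}
\nu_j(J)\le\exp(-N_{j-2}).
\end{equation}
By Proposition~\ref{p.LD}, all sites of $Q_{N_j}$ are $N_{j-1}$-good for $(\xi(t),E)$, except for $t$ in a set of length at most $|Q_{N_j}|\exp(-N_{j-2}^2)$. Take $t$ outside this set. Let $\phi$ be an eigenvector of $H_j(\xi(t))$ with eigenvalue $z\in J$, extended by zero. Then $|z-E|\le e^{-2N_{j-1}}$, and $(H(\xi(t))-z)\phi=0$ on $Q_{2N_j}$. Lemma~\ref{l.decay}(i), with $N=N_{j-1}$ and $L=N_j$, gives $|\phi(0)|\le\exp(-N_j^\beta)\|\phi\|_*$.

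The sum of $\|\phi\|_*^2$ over an orthonormal family is at most $\sum w(n)\le1$. Hence
\[
\nu_j(J)\le|Q_{N_j}|\exp(-N_{j-2}^2)+\exp(-2N_j^\beta),
\]
which implies~\eqref{e.dos2}.

\smallskip
\emph{Step 3.} The restriction of a simple measure to an interval is simple. By Lemma~\ref{l.tame}, $\nu_j|_I$ is a sum of at most $N_{j+2}^C$ simple measures, each of them dominated by $\nu_j|_I$. For $|h|\le\sqrt{s_j}$ we have $I_0-h\subseteq I$, so~\eqref{e.simple} and~\eqref{e.dos2} give
\[
|\nu_j(\cdot-h)-\nu_j|(I_0)\le N_{j+2}^C\exp(-N_{j-2}).
\]
For $s\le s_j$, the mass of $\mathsf P_s$ on $\{|h|>\sqrt{s_j}\}$ is at most $\sqrt{s_j}$. Averaging in $h$, we obtain
\[
|\mathsf P_s*\nu_j-\nu_j|(I_0)\le N_{j+2}^C\exp(-N_{j-2})+2\sqrt{s_j}.
\]
We use this for $s=s_j$ and $s=s_{j+1}$, together with~\eqref{e.dos1}, and find
\[
\|\mathsf P_{s_j}*\nu-\mathsf P_{s_{j+1}}*\nu\|_{L^1(I_0)}\le N_{j+2}^C\exp(-N_{j-2}).
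\]
The right side is summable, because $N_{j+2}=N_{j-2}^{\kappa^4}$. Thus $\mathsf P_{s_j}*\nu$ converges in $L^1(I_0)$. It also converges weakly to $\nu$, so $\nu$ has a density on $I_0$.
\end{proof}

\subsection{Localization for the Fibered Operators}
Fix $\xi$, and let $u_E(n):=\frac{d\mu_n^\xi}{d\mu^\xi}(E)$. Up to complex conjugation, this function of $E$ represents the projection of $\delta_n$ onto the cyclic subspace of $\delta_0$. Hence
\begin{equation}\label{e.RN}
u_E(0)=1,\qquad\int|u_E(n)|^2\,d\mu^\xi\le1,\qquad\int\|u_E\|_*^2\,d\mu^\xi\le1 .
\end{equation}
Since $\delta_n$ lies in the domain of $H(\xi)$, we have $\int_ZE\,d\mu_n^\xi=\sum_mH(\xi)_{nm}\mu_m^\xi(Z)$ for every bounded Borel set $Z$. Therefore $(H(\xi)-E)u_E=0$ for $\mu^\xi$-almost every $E$. Set $\gamma:=\kappa^{-6}$ and
\[
\|u\|_\gamma:=\sum_ne^{|n|^\gamma}|u(n)|,\qquad
\Gamma(\xi):=\sum_ne^{|n|^\gamma}|\mu_n^\xi|(I_0)=\int_{I_0}\|u_E\|_\gamma\,d\mu^\xi(E).
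\]

\begin{proposition}\label{p.loc}
The function $\Gamma$ is locally integrable on $\R^d$.
\end{proposition}

\begin{proof}
Fix $R\ge1$, and let $j\geq1$ be so large that $N:=N_j\ge R$ and $e^{-2N}\le\lambda_*$. Let $|\xi|\le R$, with $\xi$ outside the set $X_N$ of Lemma~\ref{l.double}, and let
\[
2N_{j+3}\le|n|\le2N_{j+4}.
\]
Suppose that $E\in I_0$, $(H(\xi)-E)u=0$, $u(0)=1$ and $\|u\|_*\le e^N$. The vector $v$ of Lemma~\ref{l.trunc} has $\|v\|\ge1$ and $\|(H_j(\xi)-E)v\|\le e^{-2N}$. Thus $H_j(\xi)$ has an eigenvalue $E'\in I$ with $|E-E'|\le e^{-2N}$.

By Lemma~\ref{l.double}, all sites of $n+Q_{N_{j+3}}$ are $N$-good for $(\xi,E')$. Apply Lemma~\ref{l.decay}(i) at $(\xi_n,E')$, with $z=E$ and $L=N_{j+3}$. It gives
\[
|u(n)|\le\exp(-N_{j+3}^\beta)(1+|n|)^Me^N\le e^{-N}.
\]
By~\eqref{e.RN} and the inequalities of Cauchy--Schwarz and Chebyshev,
\[
|\mu_n^\xi|(I_0)=\int_{I_0}|u_E(n)|\,d\mu^\xi\le e^{-N}+\mu^\xi\bigl(\{E:\|u_E\|_*>e^N\}\bigr)^{1/2}\le2e^{-N}.
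\]
For $\xi\in X_N$ we use $|\mu_n^\xi|(I_0)\le1$. Altogether,
\[
\int_{|\xi|\le R}|\mu_n^\xi|(I_0)\,d\xi\le CR^de^{-N_{j-1}}\le CR^d\exp\bigl(-(|n|/2)^{\kappa^{-5}}\bigr).
\]
As $j$ varies, this covers all but finitely many $n$. The proposition follows, since $\gamma<\kappa^{-5}$.
\end{proof}

\subsection{The Spectral Measures at a Fixed Phase}

\begin{proof}[Proof of Theorems~\ref{t.ac} and~\ref{t.schr}]
Let $\widehat f\in C_c(\R^d)$. Define complex measures on $I_0$ by
\[
m_n(Z):=\int_{\R^d}\overline{\widehat f(\xi+\omega n)}\,\widehat f(\xi)\,\mu_n^\xi(Z)\,d\xi .
\]
Each $m_n$ is absolutely continuous, by Proposition~\ref{p.dos} and the bound $|\mu_n^\xi(Z)|\le\mu^\xi(Z)^{1/2}$. By Proposition~\ref{p.loc}, $\sum_n\|m_n\|_{\mathrm{TV}}<\infty$.

Let $\varphi\in C_c(I_0)$. By Lemma~\ref{l.dual}, the continuous function $\theta\mapsto\langle f,\varphi(\cL^\theta)f\rangle$ has the absolutely summable Fourier coefficients $\int\varphi\,dm_n$. It therefore equals its Fourier series at every point. Thus, for every $\theta$, the spectral measure of $\cL^\theta$ at $f$ coincides on $I_0$ with
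\[
\sum_{n\in\Z^M}e^{in\cdot\theta}m_n ,
\]
which is absolutely continuous. Such $f$ are dense in $L^2(\R^d)$, so $\one_Z(\cL^\theta)=0$ for every Borel null set $Z\subseteq I_0$.

In case (a), this is Theorem~\ref{t.ac}. In case (b) we have $\cL^\theta\ge-C\upsilon>-\Lambda$, and Theorem~\ref{t.schr} follows.
\end{proof}

\section{Expansions for the Bloch Eigenvalues and their Eigenfunctions}

In this section we are in case (a). Constants may depend on $A$, on $\omega$ and on the orders $P$ and $k$. We write $O(|\xi|^\infty)$ for a quantity that is $O(|\xi|^P)$ for every $P$.

\subsection{Construction and Expansion of the Bloch Waves}

\begin{proof}[Proof of Theorem~\ref{t.bloch}]
\emph{Step 1.} Suppose that $\Gamma(\xi)<\infty$. For $\mu^\xi$-almost every $E\in I_0$, the sequence $u_E$ is rapidly decreasing, so it is an eigenvector of $H(\xi)$. There are only countably many eigenvalues, and therefore $\mu^\xi$ is atomic on $I_0$. At an atom $E$,
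\begin{equation}\label{e.atom}
u_E=\frac{\one_{\{E\}}(H(\xi))\delta_0}{\mu^\xi(\{E\})},\qquad\mu^\xi(\{E\})=\|u_E\|^{-2},\qquad\|u_E\|_\gamma<\infty .
\end{equation}
For almost every $\xi$ we have $\Gamma(\xi+\omega n)<\infty$ for all $n$. By~\eqref{e.cov}, the spectral subspace for $I_0$ is then spanned by the vectors $\one_{\{E\}}(H(\xi))\delta_n$, and each of them has finite norm $\|\cdot\|_\gamma$. The Gram--Schmidt process in each eigenspace proves (i).

\smallskip
\emph{Step 2.} For a small $r_*>0$, define
\[
\cG:=\bigl\{\xi:0<|\xi|\le r_*,\ \Gamma(\xi)\le\exp(\log^2|\xi|)\bigr\}.
\]
By Proposition~\ref{p.loc} and Chebyshev's inequality, $|\{|\xi|\le\e\}\setminus\cG|\le C\exp(-\log^2\e)$ for $\e\le r_*$. This gives~\eqref{e.G}.

Let $\xi\in\cG$. The probability measure $\mu^\xi$ is carried by $[0,\infty)$ and has mean $H(\xi)_{00}\le\Lambda|\xi|^2$. It therefore gives mass at least $\frac12$ to $[0,2\Lambda|\xi|^2]$, which lies in $I_0$ if $r_*$ is small. Hence it has an atom $E$ such that $u:=u_E$ satisfies
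\begin{equation}\label{e.choice}
0\le E\le2\Lambda|\xi|^2,\qquad u(0)=1,\qquad\|u\|_\gamma\le2\exp(\log^2|\xi|).
\end{equation}

\smallskip
\emph{Step 3.} Let $N:=|\xi|^{-1/(4M+4)}$ and $Q:=Q_N$. By~\eqref{e.dioph}, we have $|\xi_n|\ge c|\xi|^{1/4}$ for $n\in Q\setminus\{0\}$, if $r_*$ is small. By ellipticity and the min-max principle, the second eigenvalue of $H(\xi)_Q$ is at least $c|\xi|^{1/2}$. Let $E_Q$ be the first eigenvalue, and $\phi$ a corresponding unit eigenvector.

Fix $P\ge2$. The tails of $u$ and $\chi_{\le P}$ outside $Q$ are $O(|\xi|^\infty)$ in every polynomially weighted norm, by~\eqref{e.choice} and the smoothness of the correctors. In view of~\eqref{e.quasi},
\[
\|(H(\xi)_Q-E)\one_Qu\|+\|(H(\xi)_Q-\lambda_{\le P})\one_Q\chi_{\le P}\|=O(|\xi|^{P+1}).
\]
Both vectors have norm at least one, and both $E$ and $\lambda_{\le P}$ are $O(|\xi|^2)$. The spectral theorem gives
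\[
|E-E_Q|+|\lambda_{\le P}-E_Q|=O(|\xi|^{P+1}),
\]
as well as
\[
\one_Qu=c_1\phi+O(|\xi|^P),\qquad\one_Q\chi_{\le P}=c_2\phi+O(|\xi|^P)
\]
in $\ell^2$, for some scalars $c_1,c_2$. Since $\chi_{\le P}=\delta_0+O(|\xi|)$, we have $|\phi(0)|=1+O(|\xi|)$. Both vectors take the value $1$ at $n=0$, so $c_1-c_2=O(|\xi|^P)$. Hence $\|\one_Q(u-\chi_{\le P})\|=O(|\xi|^P)$.

Passing to the $\ell^1$ norm with weight $(1+|n|)^k$ costs at most a factor $CN^{k+M}$. We absorb it by applying the estimate with a larger $P$ and then discarding the extra terms. In this way we obtain, for all $P,k\in\N_0$,
\begin{equation}\label{e.final}
|E-\lambda_{\le P}(\xi)|+\sum_n(1+|n|)^k|u(n)-\chi_{\le P}(n;\xi)|\le C|\xi|^{P+1}.
\end{equation}
This is~\eqref{e.expansion} for $\lambda(\xi):=E$ and $\Phi_\xi:=u$.

Finally, \eqref{e.atom} and~\eqref{e.final} give $\mu^\xi(\{E\})>\frac12$ if $r_*$ is small. Thus $\lambda(\xi)$ is the median of $\mu^\xi$, and it is a measurable function of $\xi$. By~\eqref{e.atom}, so is $\Phi_\xi$.
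\end{proof}

\subsection{Homogenization of the Functional Calculus}

\begin{proof}[Proof of Theorem~\ref{t.global}]
Let $\mathcal X\subseteq L^2(\R^d)$ consist of the functions whose Fourier transform vanishes outside $\{|\xi|\le1:\e\xi\in\cG\}$. The operator $\overline\cL_\e$ is bounded and self-adjoint on $\mathcal X$. For $g\in\mathcal X$, define
\begin{align*}
\mathcal Ug(x)&:=(2\pi)^{-d/2}\int e^{i\xi\cdot x}\,\Phi_{\e\xi}\Bigl(\theta+\frac{\omega^tx}\e\Bigr)\widehat g(\xi)\,d\xi\\
&\hphantom{:}=\sum_ne^{in\cdot(\theta+\omega^tx/\e)}\bigl(\widehat\Phi_{\e D}(n)g\bigr)(x).
\end{align*}
Here $\widehat\Phi_{\e D}(n)$ is the Fourier multiplier whose symbol is the $n$th Fourier coefficient of $\Phi_{\e\xi}$. By~\eqref{e.final}, the norms of these multipliers decrease faster than any power of $|n|$. Hence $\mathcal U$ is bounded from $\mathcal X$ to $H^2(\R^d)$. The operator $\mathcal S_{\e,P}$ is given by the same formula with $\chi_{\le P}$ in place of $\Phi$. So~\eqref{e.final} with $k=M+1$ gives
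\begin{equation}\label{e.US}
\|(\mathcal U-\mathcal S_{\e,P})g\|_{L^2}\le C\e^{P+1}\|g\|_{L^2}\qquad\forall g\in\mathcal X .
\end{equation}

Differentiating under the integral, we find $\cL_\e\mathcal U=\mathcal U\overline\cL_\e$ on $\mathcal X$. Thus $\mathcal U$ intertwines the resolvents at all nonreal points, and consequently
\[
\varphi(\cL_\e)\,\mathcal U=\mathcal U\,\varphi(\overline\cL_\e)
\]
for every bounded Borel function $\varphi$. Together with~\eqref{e.US}, this proves the estimate for the orthogonal projection of $f$ onto $\mathcal X$.

By~\eqref{e.G}, used with the exponent $2P+2+d$, the remaining part of $f$ has norm at most $C\e^{P+1}\|\widehat f\|_{L^\infty}$. On functions with Fourier support in the unit ball, $\mathcal S_{\e,P}$ is bounded uniformly in $\e$ and $\theta$. The contribution of this part is therefore also within the stated bound.
\end{proof}

\end{document}
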